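\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Every Nevanlinna surface carries a Serrin domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Serrin domain supports a positive solution of $\Delta u+2=0$ with zero Dirichlet data and constant Neumann data. Hauswirth and Mira recently classified the planar ones with two ends. We study an arbitrary number $k$ of ends. To each simply connected immersed Serrin domain with $k$ ends and a base point we attach a meromorphic function on $\C$ whose Schwarzian derivative is a polynomial of degree $k-2$, and we prove that every such function occurs. This gives a proper map from the moduli space onto $\C^{k-1}\times\C^*$. The construction is not perturbative, and it also produces Serrin domains with infinitely many ends.
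\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main theorem}
Serrin's overdetermined problem asks for the domains $\Omega$ that carry a function $u>0$ with
\begin{equation}\label{serrin}
\Delta u+2=0\ \text{ in }\Omega,\qquad u=0,\quad |\nabla u|=1\ \text{ on }\partial\Omega .
\end{equation}
Any other positive Neumann constant reduces to this one by a dilation. The bounded solutions are balls \cite{Se,We}. In the plane, the unbounded ones of finite connectivity are sorted by their number $k$ of ends. Ros and Sicbaldi \cite{RS} showed that $k\ne1$, and that $k=2$ forces a symmetric band. Non-flat bands were found by Fall, Minlend and Weth \cite{FMW} and by D\'avila, del Pino, Musso and Wheeler \cite{DDMW}. Cerezo, Fern\'andez and Mira \cite{CFM} constructed an explicit one-parameter family of them, and Hauswirth and Mira \cite{HM} proved that this family contains every band.

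The case $k\geq3$ is singled out as a further goal in \cite{RS} and in \cite{HM}, but we know of no example in the literature. The model to follow comes from constant mean curvature (CMC) surfaces. Gro{\ss}e-Brauckmann, Kusner and Sullivan \cite{GKS1,GKS2} described all coplanar CMC surfaces of genus zero with $k$ ends by spherical metrics on the disk, and these metrics are governed by polynomials of degree $k-2$, see \cite{Ku,GKKRS}. Their surfaces are Alexandrov embedded, that is, they bound immersed solids. The matching class for \eqref{serrin} is the following. It contains all smooth planar domains on which \eqref{serrin} has a positive solution.

\begin{definition}
A \emph{Serrin domain} is a connected smooth surface $\overline\Omega$ with nonempty boundary and interior $\Omega$, together with an immersion $w:\overline\Omega\to\C$ whose metric $|dw|$ is complete, and a function $u\in C^2(\overline\Omega)$ that is positive in $\Omega$ and solves \eqref{serrin} in the coordinate $w$. It has \emph{$k$ ends} if $\partial\Omega$ consists of $k$ noncompact curves.
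\end{definition}

Let $\cM_k$ be the set of simply connected Serrin domains with $k$ ends and a base point $o\in\Omega$, translated so that $w(o)=0$. To such a domain we attach the solutions of the holomorphic equation
\begin{equation}\label{hill}
\psi''+2u_{ww}\,\psi=0 .
\end{equation}
Put $\chi=\psi'+2u_w\psi$, and let $\psi_1,\psi_2$ be the solutions with $(\psi_1,\psi_2)(o)=(-1,0)$ and $(\chi_1,\chi_2)(o)=(0,1)$. The \emph{developing map} of $\Omega$ is
\begin{equation}\label{dev}
\Pi=\chi_1/\chi_2:\Omega\to\C\cup\{\infty\}.
\end{equation}
It is not holomorphic in $w$. We will see that it is a local diffeomorphism which collapses each boundary curve to a point.

On the other side, let $\cN_k$ be the set of meromorphic functions $f$ on $\C$ with $f(0)=0$ and $f'(0)=1$ whose Schwarzian derivative $\cS(f)=(f''/f')'-\frac12(f''/f')^2$ is a polynomial of degree $k-2$. The pair $(\C,f)$ is called a \emph{Nevanlinna surface}. The value $f''(0)$ and the coefficients of $\cS(f)$ identify $\cN_k$ with $\C^{k-1}\times\C^*$. We prove:

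\begin{theorem}\label{main}
Let $k\geq2$.
\begin{enumerate}
\item[(i)] For each element of $\cM_k$ there are a unique diffeomorphism $z:\Omega\to\C$ with $z(o)=0$ and a unique $f\in\cN_k$ such that $\Pi=f\circ z$.
\item[(ii)] Every $f\in\cN_k$ arises in this way from a Serrin domain with $k$ ends.
\item[(iii)] The resulting map $\cM_k\to\cN_k$ is proper. For every path $(f_s)_{0\le s\le1}$ in $\cN_k$ there is a compact connected set of pairs $(s,\Omega)$, with $\Omega\in\cM_k$ lying over $f_s$, in which every $s$ appears.
\end{enumerate}
\end{theorem}

Here $\cM_k$ has the topology of locally uniform convergence of $f,w,u$ as functions of $z$.

Part (ii) is a case of a more general statement. Let $f$ be meromorphic and locally injective on $S=\C$ or $S=\D$. A \emph{logarithmic end} over a value $a$ is a component of the preimage of a small disk $D$ around $a$ which $f$ maps as a universal covering onto $D\setminus\{a\}$. We say that $f$ is of \emph{Speiser type} if two conditions hold. First, every value has a disk around it such that each component of its preimage is either mapped bijectively onto the disk or is a logarithmic end. Second, the set of values under logarithmic ends is finite and nonempty.

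\begin{theorem}\label{speiser}
Every function $f$ of Speiser type with $f(0)=0$ is the developing map of a Serrin domain with interior $S$. The boundary curves of this domain are real analytic and noncompact, and they correspond bijectively to the logarithmic ends of $f$.
\end{theorem}

The elliptic modular function, for example, yields a Serrin domain with infinitely many ends.

\subsection{Discussion of the main result}
Theorem \ref{main} solves the existence half of the classification problem in genus zero, for all $k$ at once. It gives an invariant defined on the whole moduli space and determines its exact range. Moving the base point and rotating the plane use three of the $2k$ real parameters of $\cN_k$. This leaves $2k-3$, the dimension found in \cite{GKS2}. No smallness is imposed on the necks, and no symmetry on the domain. The proof uses neither gluing nor the classification of bands.

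We do not prove that the map $\cM_k\to\cN_k$ is injective. In \cite{GKS2} the frame that plays the role of \eqref{hill} is unitary, so a spherical metric can be prescribed first, and uniqueness then comes from the maximum principle. In our problem the corresponding metric is coupled to $u$, see \eqref{rho} and \eqref{divu}. We also do not decide which of the domains are embedded, or study the asymptotics of their ends.

Several ingredients have earlier sources. Equation \eqref{hill} linearizes the Riccati equation satisfied by the Schwarz function of the boundary, which appears in the work of Khavinson and his coauthors on analytic content \cite{Kh,ABKT}. On a band it is equivalent to the linear system of \cite{HM} at one value of the spectral parameter. For harmonic $u$, the form $\alpha$ in \eqref{pq} is the one behind Traizet's correspondence with minimal surfaces \cite{Tr}. The left sides of \eqref{rho} are the curvature and the Schwarzian tensor of a conformal metric, as in \cite{Ep,OS}. The function $P$ is Weinberger's \cite{We}.

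\subsection{Sketch of the proof}
The idea is to prescribe the image of $\Pi$ and to solve for $w$ and $u$. In these variables the free boundary becomes a fixed set of points.

{\bf\underline{Section \ref{sec:dev}:}} We rewrite $\Delta u+2=0$ in the coordinate $\zeta=\Pi$. It becomes an elliptic system for $u$ and a conformal factor $\rho$, plus one holomorphic constraint.

{\bf\underline{Section \ref{sec:est}:}} The function $e^{-\rho/2}$ is convex in every chart. Together with an area inequality, this carries bounds from the base point to the rest of the surface and gives compactness.

{\bf\underline{Section \ref{sec:disk}:}} Using the Leray--Schauder degree, we show that every compact disk spread over the sphere is the image of a solution with $u=0$ and $|\nabla u|<1$ on its boundary.

{\bf\underline{Section \ref{sec:ends}:}} We prove that a logarithmic end at which $u$ tends to zero opens up, in the coordinate $w$, into a complete analytic boundary curve on which $|\nabla u|=1$. This is where the Neumann condition appears.

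{\bf\underline{Section \ref{sec:proof}:}} We exhaust the given surface by disks and pass to the limit. For the converse, we show that the developing map of a Serrin domain is of Speiser type and apply a theorem of Nevanlinna.

\section{The developing map}\label{sec:dev}

\subsection{Frames}
Let $S$ be a simply connected surface, $w:S\to\C$ a local diffeomorphism, and $u$ a solution of $\Delta u+2=0$ in the coordinate $w$. The adjective \emph{flat} refers to the metric $|dw|$, whose area element is $dA_w$. Set
\begin{equation}\label{pq}
p=2u_w,\qquad P=|p|^2+2u,\qquad \alpha=d\bar w+p^2dw .
\end{equation}
Then $du=\Re(p\,dw)$ and $p_{\bar w}=-1$. The function $p_w$ is holomorphic, and $\Delta P=4|p_w|^2\geq0$.

Let $\psi=(\psi_1,\psi_2)$ solve \eqref{hill}, and let $\chi=\psi'+p\psi$. Equivalently,
\begin{equation}\label{frame}
d\psi=(\chi-p\psi)\,dw,\qquad d\chi=p\chi\,dw-\psi\,\alpha .
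\end{equation}
We call $F=(\psi,\chi)$ a \emph{frame} if the constant $\chi_1\psi_2-\chi_2\psi_1$ equals $1$. Two frames differ by an element of $SL(2,\C)$. The frame used in \eqref{dev} is said to be \emph{normalized} at $o$. For $\Pi=\chi_1/\chi_2$ we obtain from \eqref{frame}
\begin{equation}\label{dPi}
d\Pi=\alpha/\chi_2^2 .
\end{equation}

We say that $(w,u)$ is \emph{admissible} if $u>0$ and $P\le1$. In that case
\begin{equation}\label{adm}
2u\le1-|p|^2,\qquad (1-|p|^2)|dw|\le|\alpha|\le2|dw| .
\end{equation}
So $\Pi$ is a local diffeomorphism and the coefficients of \eqref{frame} are bounded. Along a path of flat length $\ell$, the frame is therefore multiplied by a matrix at distance at most $e^{C\ell}-1$ from the identity. In particular it converges along paths of finite flat length.

A \emph{solution on $(S,\Pi)$} will mean an admissible pair with a frame whose developing map is $\Pi$. We give $S$ the complex structure that makes $\Pi$ holomorphic, which is not the complex structure of $w$. A \emph{chart} is a coordinate $\zeta=\chi_1/\chi_2$ given by any frame. Disks, segments, gradients and the area element $dA$ refer to a chart unless we say otherwise.

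\subsection{The equations in a chart}
Write $\alpha=e^{\sigma+i\tau}d\zeta$, so that $\chi_2^2=e^{\sigma+i\tau}$, and define
\begin{equation}\label{defs}
\rho=\sigma-2u,\qquad n=\bar p\,e^{i\tau},\qquad \Lambda=\frac{e^{2\sigma}}{1-|n|^4},\qquad W=\frac{1-|n|^2}{1+|n|^2}.
\end{equation}
Since $\bar\alpha-\bar p^2\alpha=(1-|p|^4)dw$, we have
\begin{equation}\label{dw}
e^{\sigma+i\tau}dw=\Lambda\,(d\bar\zeta-n^2d\zeta),\qquad dA_w=\Lambda\,dA ,
\end{equation}
and $\zeta$, $w$ induce opposite orientations. The real and imaginary parts of $p\,dw$ then give
\begin{equation}\label{n}
\frac{n}{1+|n|^2}=2e^{-\sigma}u_\zeta,\qquad \Im(p\,dw)=-\frac{\Im(2u_\zeta\,d\zeta)}{W}.
\end{equation}
In particular $2|\nabla u|<e^\sigma$ and $W^2=1-4e^{-2\sigma}|\nabla u|^2$.

By \eqref{frame}, $d\log\chi_2=p\,dw-\psi_2\chi_2\,d\zeta$. Hence
\begin{equation}\label{dsigma}
d(\sigma+i\tau)=2p\,dw+2\rho_\zeta\,d\zeta,
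\end{equation}
\begin{equation}\label{entries}
\psi_2=-\rho_\zeta/\chi_2,\qquad\chi_1=\zeta\chi_2,\qquad\psi_1=\zeta\psi_2-1/\chi_2 .
\end{equation}
Thus, where $\zeta$ is bounded, \emph{a bound for $F$ is equivalent to a bound for $|\rho|+|\nabla\rho|$}. Any point can be moved to $\zeta=0$ by a unitary change of frame, which preserves $\|F\|$.

From \eqref{frame} we also get $d(\psi_2\chi_2)=\chi_2^2dw-\psi_2^2\alpha$. By \eqref{dw} and \eqref{entries} this reads
\begin{equation}\label{rho}
\rho_{\zeta\bar\zeta}=-\Lambda,\qquad \rho_{\zeta\zeta}-\rho_\zeta^2=\Lambda n^2 .
\end{equation}
Finally, $d(p\,dw)=dw\wedge d\bar w$ and \eqref{n} give
\begin{equation}\label{divu}
\operatorname{div}\left(\nabla u/W\right)=-2\Lambda .
\end{equation}

The quantities \eqref{defs} can be defined in any holomorphic coordinate $z$ by writing $\alpha=e^{\sigma+i\tau}dz$. If $\zeta=R(z)$, this adds $\log|R'|$ to $\sigma$ and to $\rho$. The formulas \eqref{dw}--\eqref{dsigma}, \eqref{rho} and \eqref{divu} persist, except that the right side of the second equation in \eqref{rho} gains the term $\frac12\cS(R)$.

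\subsection{Recovering the domain}
The passage to a chart can be reversed. Fix $\gamma\in(0,1)$.

\begin{lemma}\label{converse}
Let $\rho,u\in C^{2,\gamma}(\overline\D)$ be functions of $z$, put $\sigma=\rho+2u$, and assume $2|\nabla u|<e^\sigma$. Define $n$ with $|n|<1$ by the first equation in \eqref{n}, and $\Lambda,W$ by \eqref{defs}. Assume that $\rho_{z\bar z}=-\Lambda$ and that \eqref{divu} holds. Then
$$\cD:=\rho_{zz}-\rho_z^2-\Lambda n^2$$
is holomorphic. Suppose in addition that $\cD=\frac12\cS(R)$ for a locally injective meromorphic function $R$ with
$$R(0)=0,\qquad \sigma(0)=\log|R'(0)|,\qquad \rho_z(0)=R''(0)/(2R'(0)).$$
Then there is an immersion $w\in C^{2,\gamma}(\overline\D)$ in which $\Delta u+2=0$ and $|p|=|n|$, and whose developing map, normalized at $0$, is $R$.
\end{lemma}
\begin{proof}
By elliptic regularity, $\rho$ and $u$ are smooth in $\D$. Put $\omega=e^{-\sigma}\Lambda(d\bar z-n^2dz)$ and $\beta=\bar n\,\omega$. Then $\Re\beta=du$ and $\Im\beta=-\Im(2u_zdz)/W$, so \eqref{divu} says that
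$$d\beta=\Lambda\,d\bar z\wedge dz=\omega\wedge\bar\omega .$$
Therefore $2\beta+2\rho_zdz$ is closed. Its real part is $d\sigma$, so it equals $d(\sigma+i\tau)$ for a real function $\tau$.

Set $X=e^{\sigma+i\tau}$, $\vartheta=e^{-i\tau}\omega$ and $p=\bar ne^{i\tau}$. Then $p\vartheta=\beta$ and $\bar\vartheta+p^2\vartheta=X\,dz$. We differentiate the last identity. On the right, $d(X\,dz)=2\beta\wedge X\,dz=2p\,\vartheta\wedge\bar\vartheta$. On the left,
$$d(p^2\vartheta)=2p\,d\beta-p^2d\vartheta=2p\,\vartheta\wedge\bar\vartheta-p^2d\vartheta .$$
Hence $d\bar\vartheta=p^2d\vartheta$, and $d\vartheta=0$ because $|p|<1$. Write $\vartheta=dw$. Now $\Re\beta=du$ gives $p=2u_w$, and $d\beta=dw\wedge d\bar w$ gives $p_{\bar w}=-1$. So $\Delta u+2=0$.

By the definition of $\cD$,
\begin{equation}\label{drho}
d\rho_z=(\rho_z^2+\cD)\,dz-X\,dw .
\end{equation}
Differentiating and using $dX=2X(p\,dw+\rho_zdz)$, we find $d\cD\wedge dz=0$. So $\cD$ is holomorphic.

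For the last assertion take $\tau(0)=\arg R'(0)$, and pass to the coordinate $\zeta=R(z)$ near $0$. In it $\cD=0$, $X(0)=1$ and $\rho_\zeta(0)=0$. Define $\chi_2=\sqrt X$, and define $\psi_2,\chi_1,\psi_1$ by \eqref{entries}. The formula for $dX$ and \eqref{drho} show that these functions satisfy \eqref{frame}. They form the normalized frame, so $\Pi=R$ near $0$. Both maps are meromorphic in $z$, by \eqref{dPi}, so they agree on $\D$.
\end{proof}

\section{A priori estimates and compactness}\label{sec:est}

In this section we work with a solution on some $(S,\Pi)$, and in a chart we put
$$y=e^{-\rho/2}.$$

\subsection{Convexity and area}

\begin{lemma}\label{convex}
Along a unit speed curve of curvature $\varkappa$ we have $y''+\frac14\varkappa^2y\geq\frac12y^{-3}$. In particular $y$ is convex along segments. On any segment issuing from a point $x$,
\begin{equation}\label{ermakov}
e^{\rho}\le e^{\rho(x)}+2|\nabla y(x)|^2 .
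\end{equation}
\end{lemma}
\begin{proof}
Let $e$ be the unit tangent, and let $\rho_e,\rho_\perp$ be the derivatives in the directions $e,ie$. By \eqref{rho},
$$D^2\rho(e,e)=\tfrac12(\rho_e^2-\rho_\perp^2)-2\Lambda\big(1-\Re(n^2e^2)\big)\le\tfrac12(\rho_e^2-\rho_\perp^2)-e^{2\rho},$$
since $2\Lambda(1-|n|^2)\geq e^{2\sigma}\geq e^{2\rho}$. As $\rho''=D^2\rho(e,e)+\varkappa\rho_\perp$, we get
$$y''/y\geq\tfrac14\rho_\perp^2-\tfrac12\varkappa\rho_\perp+\tfrac12y^{-4}\geq-\tfrac14\varkappa^2+\tfrac12y^{-4}.$$
On a segment, $y'^2+\frac12y^{-2}$ does not increase as long as $y'<0$, and afterwards $y$ does not decrease. This gives \eqref{ermakov}.
\end{proof}

Since $u\le\frac12$ and $2|\nabla u|<e^\sigma$, estimate \eqref{ermakov} also bounds $|\nabla u|$ along the segment.

\begin{lemma}\label{area}
For every compactly supported Lipschitz function $\eta\geq0$,
$$\int\eta\,dA_w\le\int\big(2e^{2\sigma}\eta+e^\sigma|\nabla\eta|\big)\,dA .$$
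If $\overline S$ is a compact disk and $u=0$ on its boundary, one may take $\eta=1$.
\end{lemma}
\begin{proof}
Integrating by parts in the coordinate $w$ and using \eqref{adm},
$$\int\eta|p|^2dA_w\le\int(2u\eta+u|\nabla_w\eta|)\,dA_w\le\int(1-|p|^2)\big(\eta+\tfrac12|\nabla_w\eta|\big)\,dA_w .$$
Add $\int\eta(1-|p|^2)dA_w$ to both sides. Then use $(1-|p|^2)dA_w\le e^{2\sigma}dA$ and $|\nabla_w\eta|\le2e^{-\sigma}|\nabla\eta|$.
\end{proof}

Let $\mu=-\Delta\rho\,dA=4\,dA_w$. By letting $\eta$ approach a characteristic function, we see that if $\rho\le M$ on a convex open set $K$ of diameter at most $2$, then
\begin{equation}\label{mass}
\mu(K)\le C(M)\operatorname{diam}K .
\end{equation}

\subsection{Estimates on disks and sectors}
A \emph{disk in $S$} is an open set that a chart maps bijectively onto a Euclidean disk.

\begin{lemma}\label{disk}
Let $D$ be a disk in $S$ with center $x$ and radius $R\le1$. If $\rho\le M$ on $D$ and $\rho(x)\geq-M$, then $|\rho|\le C(M)$ on $D$, and $|\nabla\rho|\le C(M)/R$ on the concentric disk of radius $R/2$.
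\end{lemma}
\begin{proof}
Let $D_s$ be the concentric disk of radius $s$. By Jensen's formula and \eqref{mass}, the mean of $\rho$ on $\partial D_r$ equals
$$\rho(x)-\int_0^r\frac{\mu(D_s)}{2\pi s}\,ds\geq-C .$$
Since $\rho\le M$, we have $y\le C$ on $\partial D_r$ outside a set of angular measure less than $1$. So each point of $\partial D_r$ lies on an arc of angle at most $2$ whose endpoints satisfy $y\le C$. In the angular variable, $y''+\frac14y\geq0$ by Lemma \ref{convex}. The maximum principle for this inequality holds on intervals shorter than $2\pi$, so $y\le C$ on $D$. The gradient bound follows because $y$ is convex.
\end{proof}

By \eqref{ermakov}, the hypotheses of Lemma \ref{disk} hold as soon as $|\rho|+|\nabla\rho|$ is bounded at the center. Using chains of disks, we conclude that \emph{a bound for $F$ at one point gives bounds for $F$ on compact sets}. These bounds depend only on the chains, not on the solution.

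\begin{lemma}\label{ball}
Let $x$ be the center of a disk of radius $R\le1$ in $S$, with $|\zeta(x)|\le1$ and $\|F(x)\|\le M$. There is $c=c(M)>0$ such that this disk contains a neighborhood of $x$ which $w$ maps isometrically onto a disk of radius $cR$. Moreover $u(x)\geq c^2R^2/2$.
\end{lemma}
\begin{proof}
Along flat geodesics from $x$ of length at most $1$ the frame is bounded. By \eqref{dPi}, $\Pi$ is then Lipschitz for the spherical metric. So these geodesics stay in the concentric disk of radius $R/2$ up to length $cR$, and can be prolonged that far. On the resulting flat ball, $u\geq\frac12(c^2R^2-|w-w(x)|^2)$ by the maximum principle.
\end{proof}

Now let $E\subset S$ be a logarithmic end. Choose a chart in which it lies over $0$, and write
$$E=\{(r,\theta):0<r<2r_0,\ \theta\in\R\},\qquad\zeta=re^{i\theta},\qquad r_0\le\tfrac12 .$$
We say that $\theta_0$ is \emph{$M$-good} if $|\rho|+|\nabla\rho|\le M$ on the arc $\{r=r_0,\ |\theta-\theta_0|\le3\pi\}$. Every $\theta_0$ is $M$-good for some $M$.

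\begin{lemma}\label{sector}
If $\theta_0$ is $M$-good, then $|\rho|+|\nabla\rho|\le C(M,r_0)$ on the sector
$$\{r\le r_0/2,\ |\theta-\theta_0|\le2\pi\}.$$
\end{lemma}
\begin{proof}
Estimate \eqref{ermakov}, applied along inward rays, gives $y\geq c$. Let $x$ be a point of the sector. Every non-radial line through $x$ extends in both directions to the arc $r=r_0$, and changes $\theta$ by less than $\pi$ on the way. On this chord $y$ is positive and convex, with bounded values at the endpoints, and both endpoints are at distance at least $r_0/2$ from $x$. This bounds $y(x)$ and the derivative of $y$ at $x$ along the chord.
\end{proof}

\subsection{Compactness}
A half-open segment in $S$, of finite length in its chart, is \emph{divergent} if it leaves every compact subset of $S$. A solution is \emph{of Dirichlet type} if $u\to0$ along every divergent segment.

\begin{proposition}\label{compact}
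Let $f$ be meromorphic and locally injective on $S=\C$ or $\D$, with $f(0)=0$. Let $S_j\subset S$ be simply connected domains such that each compact subset of $S$ lies in $S_j$ for large $j$. Let $f_j$ be meromorphic and locally injective on $S_j$, with $f_j\to f$ locally uniformly. Assume that each $(S_j,f_j)$ carries a solution $(w_j,u_j)$ of Dirichlet type, with frame normalized at $0$ and $w_j(0)=0$.

Then a subsequence converges smoothly on compact sets to a solution $(w,u)$ on $(S,f)$, normalized at $0$. Moreover $u\to0$ along every ray of every logarithmic end of $f$.
\end{proposition}
\begin{proof}
The frames are uniformly bounded on compact sets. By Lemma \ref{ball}, locally $u_j\geq c$, so $|p_j|$ stays away from $1$. On the flat balls of that lemma the functions $p_j$ are harmonic and bounded. So all $w$-derivatives of $u_j$ and of the frames are locally bounded. By \eqref{dPi} the changes of coordinates between $w_j$ and $\zeta$, and their inverses, have locally bounded derivatives as well. This gives the convergence.

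Fix a ray $\theta=\theta_0$ in a logarithmic end, and a point $x=(r,\theta_0)$ with $r$ small. Take $x_j\to x$ with $f_j(x_j)=f(x)$. For large $j$, the branch of $f_j^{-1}$ through $x_j$ does not extend to the disk of radius $2r$ about $f(x)$. Otherwise, by Koebe's distortion theorem, these univalent branches would subconverge to a branch of $f^{-1}$ on that disk, and the ray would converge in $S$.

So $S_j$ contains a divergent segment of length at most $2r$ issuing from $x_j$, along which $u_j\to0$. By Lemma \ref{sector} applied to the limit, the $j$-th frame at $x_j$ is bounded for large $j$ by a constant independent of $r$. Then \eqref{ermakov} gives $u_j(x_j)\le Cr$, and so $u(x)\le Cr$.
\end{proof}

\section{The Dirichlet problem on a compact disk}\label{sec:disk}

This section is devoted to the following result, which plays the part of the Riemann mapping theorem.

\begin{theorem}\label{riemann}
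Let $R$ be meromorphic and locally injective on a neighborhood of $\overline\D$, with $R(0)=0$. Then $(\D,R)$ carries a solution, normalized at $0$ and of class $C^{2,\gamma}(\overline\D)$, with $u=0$ on $\partial\D$.

If $R$ depends continuously on a parameter $s\in[0,1]$, there is a compact connected set of pairs, formed by a value of $s$ and such a solution, in which every $s$ appears.
\end{theorem}

\subsection{The fixed point problem}
Put $R_t(z)=R(tz)$. For $0<t\le1$ we look for a solution on $(\D,R_t)$ in the form $\rho=\log t+a$, $u=tb$, using the coordinate $z$.

Given $t\in[0,1]$ and $a,b\in C^{1,\gamma}(\overline\D)$, put $\tilde\sigma=a+2tb$. Assume $2|\nabla b|<e^{\tilde\sigma}$ on $\overline\D$. Define $n$ by $n/(1+|n|^2)=2e^{-\tilde\sigma}b_z$, define $W$ by \eqref{defs}, and let $\lambda=e^{2\tilde\sigma}/(1-|n|^4)$. Let $\hat b$ solve the linear Dirichlet problem
\begin{equation}\label{bhat}
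\Delta\hat b+\frac{4e^{-2\tilde\sigma}}{W^2}\Big(D^2\hat b(\nabla b,\nabla b)-|\nabla b|^2\langle\nabla\tilde\sigma,\nabla\hat b\rangle\Big)=-2t\lambda W,\qquad\hat b|_{\partial\D}=0 .
\end{equation}
Let $\cC[g]$ denote the Cauchy integral of $g|_{\partial\D}$. By Privalov's theorem, $\cC$ is bounded on $C^{\gamma}$. Let $\hat a$ be the real function with
\begin{equation}\label{ahat}
\begin{gathered}
\hat a_{z\bar z}=-t^2\lambda,\qquad\cC\big[\hat a_{zz}-a_z^2-t^2\lambda n^2\big]=\tfrac12\cS(R_t),\\
\hat a(0)=\log|R'(0)|-2tb(0),\qquad\hat a_z(0)=tR''(0)/(2R'(0)).
\end{gathered}
\end{equation}
Here $\cS(R_t)(z)=t^2\cS(R)(tz)$, which also makes sense at $t=0$. To find $\hat a$, take the solution of the first equation with zero boundary values and add $\Re\Phi$, with $\Phi$ holomorphic. The second equation determines $\Phi''$, and the last two determine the rest.

By Schauder estimates, $\hat a,\hat b\in C^{2,\gamma}(\overline\D)$. The map $T_t(a,b)=(\hat a,\hat b)$ into $C^{1,\gamma}(\overline\D)^2$ is continuous in $(t,a,b)$. It is compact on bounded sets on which $|n|$ stays away from $1$.

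Let $(a,b)$ be a fixed point with $t>0$. Then \eqref{bhat} is equation \eqref{divu}, so $u>0$ in $\D$. By Lemma \ref{converse}, $\cD$ is holomorphic, so \eqref{ahat} gives $\cD=\frac12\cS(R_t)$, and the second part of the lemma applies. Since $P$ is subharmonic and $P=|n|^2<1$ on $\partial\D$, the pair $(w,u)$ is admissible. Thus fixed points give the solutions we want.

\subsection{Proof of Theorem \ref{riemann}}

\begin{claim}\label{apriori}
There are $K,\delta>0$ such that every fixed point with $0<t\le1$ satisfies $\|(a,b)\|_{C^{1,\gamma}}\le K$ and $|n|\le1-\delta$.
\end{claim}
\begin{proof}
We first show that $|\chi|\le C$. If $t$ is small, $R_t$ maps $\overline\D$ bijectively onto a small convex set, and we apply \eqref{ermakov} from the base point. For the remaining $t$, there is $\ep>0$ such that each point of $\overline\D$ is joined to $\{|z|\le1-\ep\}$ by a short segment inside $\overline\D$. The frame is bounded on $\{|z|\le1-\ep\}$ by Section \ref{sec:est}, and we apply \eqref{ermakov} again.

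By \eqref{dPi}, it follows that $|\alpha|\le Ct|dz|$. Lemma \ref{area} then shows that the flat area $A$ of $\D$ is at most $Ct^2$. Let $s$ be flat arclength along the boundary, and $\nu$ the exterior flat normal, viewed as a complex number. On the boundary $p=-|p|\bar\nu$ and $dw=i\nu\,ds$, so
\begin{equation}\label{bdry}
p\,dw=-i|p|\,ds,\qquad\alpha=(1-|p|^2)\,d\bar w .
\end{equation}
The divergence theorem gives $\int|p|\,ds=2A$. So the flat perimeter is
$$\int|p|^2ds+\int(1-|p|^2)\,ds\le2A+\int|\alpha|\le Ct .$$
Each point is at flat distance at most $\sqrt{A/\pi}$ from the boundary. So the flat diameter is at most $Ct$, and $F$ is bounded. In the coordinate $z$ this says
\begin{equation}\label{abound}
|a|\le C,\qquad|\nabla a|\le Ct .
\end{equation}

Next we bound $|p|$. Let $m$ be the value of $|p|$ at a boundary point where $P$ attains its maximum over $\overline\D$. Then $|p|\le m$ everywhere, and $m>0$. Let $\kappa$ be the flat curvature of the boundary at that point. There $u_\nu=-m$ and $u_{\nu\nu}=-2+\kappa m$, so
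$$0\le P_\nu=2m(1-\kappa m).$$
On the other hand, \eqref{bdry} gives $\tau+\arg dz=-\arg dw$ along the boundary, which $z$ traverses clockwise. Differentiating with the help of \eqref{dsigma}, we obtain
$$\kappa=2|p|+(1-|p|^2)\,e^{-\sigma}(1+\rho_r),$$
where $\rho_r$ is the radial derivative in $z$. By \eqref{abound}, $e^{-\sigma}(1+\rho_r)$ is positive for small $t$ and bounded for the other $t$. Hence $1\geq\kappa m\geq2m^2-C(1-m^2)$, which forces $m\le1-\delta$.

Equations \eqref{rho} now bound $a$ in $C^2$. The function $b$ vanishes on $\partial\D$, has bounded gradient, and solves the quasilinear equation \eqref{bhat} with $\hat b=b$, which is uniformly elliptic along $b$. The global H\"older gradient estimate \cite[Theorem 13.7]{GT} and Schauder's estimates bound $b$ in $C^2$.
\end{proof}

At $t=0$ we have $\hat b=0$. A fixed point then has $a_z$ holomorphic, with $a_{zz}=a_z^2$ and $a_z(0)=0$. So the only fixed point is $(\log|R'(0)|,0)$. The derivative of $T_0$ vanishes there, so its index is $1$.

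Enlarge $K$ if necessary so that this point satisfies the bounds of Claim \ref{apriori}. Then no fixed point lies on the boundary of the open set
$$\{(t,a,b):\ \|(a,b)\|_{C^{1,\gamma}}<2K,\ |n|<1-\delta/2\}.$$
By homotopy invariance, $I-T_1$ has Leray--Schauder degree $1$. This proves existence. If $R$ depends on $s$, the bounds are uniform in $s$, and the last assertion is the Leray--Schauder continuation theorem \cite{LS}. \qed

\section{Logarithmic ends}\label{sec:ends}

We keep the notation of Lemma \ref{sector}.

\begin{theorem}\label{ends}
Let $E$ be a logarithmic end of $(S,\Pi)$, and consider a solution such that $u\to0$ along every ray of $E$. Then the flat completion of $S$ contains a connected noncompact curve $\Gamma$ with the following properties.
\begin{enumerate}
\item[(a)] $E\cup\Gamma$ is a surface with real analytic boundary $\Gamma$. The functions $w,u$ extend smoothly to it, $w$ is an immersion, and $u=0$, $|p|=1$ on $\Gamma$.
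\item[(b)] The sectors $\{r\le r_0,\ |\theta|\le\Theta\}$ are relatively compact in $E\cup\Gamma$.
\item[(c)] Every path in $E$ of finite flat length along which $r\to0$ converges to a point of $\Gamma$.
\end{enumerate}
\end{theorem}

By Lemma \ref{sector}, $\rho$ has a limit as $r\to0$ with $\theta$ bounded, and the limit does not depend on $\theta$. After dilating the chart and decreasing $r_0$, we assume it is $0$.

In Sections \ref{sec:cone} and \ref{sec:curve}, $\theta_0$ is $M$-good. All constants and rates of convergence there \emph{depend only on $M$ and $r_0$}. On the sector of Lemma \ref{sector} the frame is bounded, and
\begin{equation}\label{near}
|\sigma|\le Cr,\qquad cr^2\le u\le\tfrac12r(1+Cr).
\end{equation}
The lower bound comes from Lemma \ref{ball}, and the upper bound from $2|\nabla u|<e^\sigma$.

\subsection{Behavior at the vertex}\label{sec:cone}
The first step resembles the light cone behavior of maximal surfaces at an isolated singularity \cite{Ec}. Here it is forced by the large opening angle.

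\begin{claim}\label{cone}
As $r\to0$, $2u/r\to1$ uniformly for $|\theta-\theta_0|\le\pi$.
\end{claim}
\begin{proof}
Only the lower bound is needed. For a function $\Psi$ of $\zeta$, the flat Laplacian is
$$\Delta_w\Psi=a^{ij}\Psi_{ij}+\langle\Delta_w\zeta,\nabla\Psi\rangle ,$$
where $(a^{ij})$ has eigenvalues $e^{-2\sigma}(1\pm|p|^2)^2$. Since $\zeta_{\bar w}=\chi_2^{-2}$, the vector $\Delta_w\zeta$ is bounded, by \eqref{frame}.

Fix $0<t<t'<\frac12$ and $\theta_1$ with $|\theta_1-\theta_0|\le\pi$. On $V=\{r\le r_1,\ |\theta-\theta_1|\le\pi\}$ define
$$\Psi=m(r)\,\ell,\qquad m(r)=t(1+r/s)^{-\ep},\qquad\ell=\tfrac13r+\tfrac23r\cos(\theta-\theta_1).$$
The small constants $\ep,r_1,s$ are chosen below, in this order. The function $\ell$ is convex, with $|\nabla\ell|\le1$ and $\operatorname{tr}D^2\ell=1/(3r)$. Uniformly in $s$,
$$|\nabla\Psi|\le(1+\ep)m,\qquad D^2\Psi=m\,D^2\ell+O(\ep m/r).$$

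Suppose that $u-\Psi$ has an interior minimum. If $\ep$ and $r_1$ are small, then at that point $|\nabla u|=|\nabla\Psi|\le t'e^\sigma$. By \eqref{n}, $|p|$ is then bounded away from $1$ in terms of $t'$. So
$$-2=\Delta_wu\geq\Delta_w\Psi\geq m\Big(\frac{c(t')-C\ep}{r}-C\Big),$$
which is false if $\ep$ and then $r_1$ are small enough.

On the sides of $V$ we have $\Psi<0$. At the vertex $u-\Psi\to0$. On $r=r_1$ we have $\Psi\le cr_1^2\le u$ if $s$ is small. Hence $u\geq\Psi$ on $V$, and so $u(r,\theta_1)\geq tr(1+r/s)^{-\ep}$. Since $t<\frac12$ was arbitrary, the claim follows.
\end{proof}

\begin{claim}\label{gauss}
As $r\to0$, $e^{-i\theta}p/\chi_2^2\to1$ uniformly for $|\theta-\theta_0|\le2$.
\end{claim}
\begin{proof}
Take a sequence of points $x_j$ with $r_j\to0$, each within angle $2$ of an $M$-good direction. By Lemma \ref{ball}, a flat ball of radius $cr_j$ about $x_j$ lies in the disk of radius $r_j/2$ about $x_j$. On this ball use the coordinate $(w-w(x_j))/r_j$, which we call $w$ again.

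Along a subsequence, $\chi_2^2$ tends to a constant $X$ with $|X|=1$, and $p$ tends to a holomorphic function. Also $u/r_j$ tends to a harmonic function $U$, and $\zeta/r_j$ tends to a function $Z\ne0$ with
$$X\,dZ=d\bar w+p^2dw .$$
Thus $Z$ is harmonic. By Claim \ref{cone}, $|Z|=2U$. Hence $0=\Delta|Z|=|Z|\,|\nabla\arg Z|^2$, and $Z=2Ue^{i\theta}$ with $\theta$ constant. Comparing the coefficients of $d\bar w$ gives $X\bar pe^{i\theta}=1$, which is the claim.
\end{proof}

\subsection{The boundary curve}\label{sec:curve}
From now until the end of the section, \emph{holomorphic} and \emph{conformal} refer to $w$. By \eqref{entries},
$$\psi_1=-1/\chi_2+O(r),\qquad\psi_1'=\chi_1-p\psi_1=p/\chi_2+O(r).$$
So Claim \ref{gauss} provides $r_2>0$ and a holomorphic branch $\xi=\log(-\psi_1\psi_1')$ such that
\begin{equation}\label{xi}
|\xi-i\theta|\le\tfrac14\ \text{ on }\{r\le r_2,\ |\theta-\theta_0|\le2\},\qquad\xi-i\theta\to0\ \text{ as }r\to0 .
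\end{equation}

\begin{claim}\label{cross}
Every path in $\{r\le r_2/2\}$ that joins $\theta=\theta_0-\frac12$ to $\theta=\theta_0+\frac12$ has flat length at least $c$.
\end{claim}
\begin{proof}
Let $x$ satisfy $r\le r_2$ and $|\theta-\theta_0|\le\frac34$, and put $\theta_*=\Im\xi(x)$. On the sector $\{r\le r_2,\ |\theta-\theta_*|\le1\}$, which contains $x$, consider the superharmonic functions
$$Bu+(\Im\xi-\theta_*)^2-(\Re\xi)^2\pm\Re\xi .$$
On the two sides they are at least $\frac9{16}-\frac5{16}$. On the outer arc they are nonnegative if $B$ is large, by \eqref{near}. Their lower limit at the vertex is nonnegative. So they are nonnegative, and $|\Re\xi(x)|\le Bu(x)\le Cr$.

Now let $x$ satisfy $r\le r_2/2$ and $|\theta-\theta_0|\le\frac12$. By Lemma \ref{ball}, the last estimate holds on a flat ball of radius $cr$ about $x$. Hence $|d\xi/dw|\le C$ at $x$. Since $\Im\xi$ changes by at least $\frac12$ across this sector, the claim follows.
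\end{proof}

We now prove (a) and (b). Let $Q=\{0<r\le r_2,\ |\theta-\theta_0|\le1\}$. Its double along the two rays is a ring domain. So $Q$ is conformally a half-open rectangle $[0,h)\times[0,1]$, with $0<h\le\infty$ and coordinate $X+iY$. The rays are the horizontal sides, and $X\to h$ means $r\to0$. By the Cauchy--Riemann equations and \eqref{xi},
$$\Big|\frac{d}{dX}\int_0^1\Re\xi\,dY\Big|=|\Im\xi(X,1)-\Im\xi(X,0)|\geq\tfrac32 .$$
Since $|\Re\xi|\le\frac14$, we conclude that $h\le\frac13$. So the vertex has become a side $\{X=h\}$.

The function
$$\varphi=\bar w+\chi_1/\psi_1=(\bar w+p)+\psi_1'/\psi_1$$
is holomorphic on $Q$, and $\varphi-\bar w=O(r)$. Thus $\Im(w+\varphi)$ and $\Re(w-\varphi)$ tend to $0$ as $X\to h$. By Schwarz reflection, $w$ extends holomorphically across the open side; this is the classical use of a Schwarz function, see \cite{Sa}.

The harmonic function $u+\frac12|w|^2$ has analytic boundary values on that side, so $u$ extends analytically too, and vanishes there. By Hopf's lemma, $u_X\ne0$ on the side. The gradient of $u$ in the rectangle has length $|p|\,|w_X|$, and $|p|\to1$. Hence $w_X\ne0$ and $|p|=1$ on the open side. It is therefore a regular analytic boundary arc in the flat completion of $S$.

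The function $\Re\xi$ tends to $0$ on this side, so $\xi$ also extends by reflection. The bounded harmonic function $\Im\xi$ is then continuous up to the two corners, where it takes the values $\theta_0\pm1$. By \eqref{xi}, $\theta$ extends continuously to the closed rectangle, and $\{|\theta-\theta_0|\le\frac12\}$ stays away from the corners.

Consequently the arcs belonging to nearby values of $\theta_0$ overlap. Their union is a connected curve $\Gamma$, on which $\theta$ is continuous and unbounded. This proves (a) and (b).

\subsection{Completeness}
It remains to prove (c). If $\theta$ is bounded along the path, (c) follows from (b). We assume that $\theta$ is unbounded, say from above, and derive a contradiction. The frame is bounded along the path. In what follows, constants depend on that bound but not on $\theta_0$.

\begin{claim}\label{good}
There is $M$ such that all large $\theta_0$ are $M$-good.
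\end{claim}
\begin{proof}
Let $\theta_1$ be large. A compact piece of the path crosses the sector $|\theta-\theta_1|\le\pi$ inside $\{r<r_0\}$. If $r$ is small enough, every non-radial line through $(r,\theta_1)$ meets this piece on both sides of the point. At the two intersections $|\nabla y|\le C$. By convexity, $|\nabla y|\le C$ at $(r,\theta_1)$.

Since $y\to1$ at the vertex, convexity along rays now gives $y\geq1-Cr$ for all large $\theta$. So there are $r_3,C_1>0$ such that, for large $\theta$ and $r\le2r_3$,
$$\rho\le1,\qquad g:=C_1r-\rho\geq0 .$$
We have $\Delta g\,dA=\mu+C_1r^{-1}dA$. By \eqref{mass}, this measure gives mass at most $Cs$ to each set $\{s/2<r\le s,\ |\theta-\theta_0|<2\pi\}$ with $s\le r_3$.

On the sector $\{r<r_3,\ |\theta-\theta_0|<2\pi\}$ apply Green's formula to $g$ and to
$$H=\big((r/r_3)^{-1/4}-(r/r_3)^{1/4}\big)\cos\frac{\theta-\theta_0}{4}.$$
The function $H$ is positive and harmonic in the chart, and it vanishes on the sides and on the outer arc. By Lemma \ref{sector}, for each fixed $\theta_0$ we have $g=O(r)$ and $\nabla g=O(1)$, so the vertex contributes nothing. The sides contribute with a favorable sign, because $g\geq0$. Summing over dyadic values of $s$,
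$$\frac12\int_{\theta_0-2\pi}^{\theta_0+2\pi}g(r_3,\theta)\cos\frac{\theta-\theta_0}{4}\,d\theta\le\int H\,\Delta g\,dA\le C .$$
So $\rho\geq-C$ at some point with $r=r_3$ and $|\theta-\theta_0|\le\pi$. Lemma \ref{disk} bounds the frame at that point. Chains of disks of bounded length carry the bound to the arc $\{r=r_0,\ |\theta-\theta_0|\le3\pi\}$.
\end{proof}

By Claims \ref{good} and \ref{cross}, the path eventually spends a flat length of at least $c$ for each unit increase of $\theta$. So it has infinite length. This contradiction proves (c), and with it Theorem \ref{ends}. \qed

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{From surfaces to Serrin domains}
We begin with Theorem \ref{speiser}. Let $f$ be of Speiser type on $S$, and exhaust $S$ by concentric disks $S_j$. By Theorem \ref{riemann}, each $(S_j,f)$ carries a normalized solution of Dirichlet type. Proposition \ref{compact} gives a solution on $(S,f)$ with $u\to0$ along the rays of all logarithmic ends.

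Let $\overline\Omega$ be the union of $S$ and the curves $\Gamma$ that Theorem \ref{ends} attaches to these ends. Then \eqref{serrin} holds on $\overline\Omega$, and we only have to check completeness.

Along a path in $S$ of finite flat length the frame converges, so $f$ tends to a value $a$. The path eventually stays in one component of the preimage of a small disk around $a$. If that component is mapped bijectively, the path converges in $S$. If it is a logarithmic end, the path converges in $\overline\Omega$ by Theorem \ref{ends}(c). So $\overline\Omega$ is complete, and Theorem \ref{speiser} is proved. \qed

We will use the following theorem of R. Nevanlinna \cite{Ne}. \emph{The functions in $\cN_k$ are of Speiser type, with exactly $k$ logarithmic ends. Conversely, if $f$ is of Speiser type on $S$ with exactly $k<\infty$ logarithmic ends, then $k\geq2$, $S=\C$, and $\cS(f)$ is a polynomial of degree $k-2$.}

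The first half of this statement and Theorem \ref{speiser} prove part (ii) of Theorem \ref{main}.

\subsection{From Serrin domains to surfaces}
Let $\Omega\in\cM_k$, with boundary curves $\Gamma_1,\dots,\Gamma_k$. By Lemma \ref{appendix} in the Appendix, $(w,u)$ is admissible. By \eqref{bdry} with $|p|=1$, the form $\alpha$ vanishes along $\Gamma_j$ and $p\,dw$ is imaginary there. So \eqref{frame} shows that along $\Gamma_j$
\begin{equation}\label{const}
\Pi\ \text{ is a constant }a_j,\qquad|\chi|\ \text{ is a positive constant}.
\end{equation}

\begin{claim}\label{dirichlet}
The solution is of Dirichlet type.
\end{claim}
\begin{proof}
Along a divergent segment, $\sigma$ is bounded above by \eqref{ermakov}. So $u$ has a limit, and $\alpha$ has finite length. If the limit were positive, the segment would have finite flat length by \eqref{adm}. It would then converge in $\overline\Omega$ to a point where $u>0$, that is, to a point of $\Omega$. This is a contradiction.
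\end{proof}

\begin{claim}\label{cover}
$\Pi$ is a covering map over the complement of $\{a_1,\dots,a_k\}$.
\end{claim}
\begin{proof}
Let $x\in\Omega$, and use the unitary chart centered at $\Pi(x)$. Let $D$ be the largest disk in $\Omega$ with center $x$, and assume that its radius is less than $1$. Then one of its radii is divergent. It is enough to show that along this radius $\Pi$ tends to one of the $a_j$.

By Lemma \ref{disk}, $|\chi|\geq c>0$ on $D$. Let $x'$ move outward along the radius, and let $x''\in\partial\Omega$ be a nearest boundary point, at flat distance $d$. By Claim \ref{dirichlet} and Lemma \ref{appendix}, $d\le\sqrt{2u(x')}\to0$. By \eqref{frame},
$$\chi(x'')=(1+O(d))\chi(x')+O(d)\psi(x'),$$
with scalar coefficients. So $\det(\chi(x'),\chi(x''))=O(d)$. By \eqref{const}, $|\chi(x'')|$ takes only finitely many values. Hence the chordal distance between $\Pi(x')$ and $\Pi(x'')\in\{a_1,\dots,a_k\}$ is $O(d)$.
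\end{proof}

Consider a component $E$ of the preimage of a small punctured disk around some $a_j$. By Claim \ref{cover} it is a covering of the punctured disk.

If a ray of $E$ converges in $\Omega$, then $E$ together with the limit point is mapped bijectively onto the disk. Otherwise $u\to0$ along all its rays, by Claim \ref{dirichlet}. In that case the covering has infinite degree. Indeed, if the degree were finite, Theorem \ref{ends}(a) and (b), applied to the universal cover of $E$, would give a compact component of $\partial\Omega$. So $E$ is a logarithmic end.

By Theorem \ref{ends}, each logarithmic end is adjacent to a curve $\Gamma\subset\partial\Omega$, which is open in $\partial\Omega$ by (a) and closed by (c). So $\Gamma$ is one of the $\Gamma_j$, and different ends give different curves.

Conversely, a small half-disk around a point of $\Gamma_j$ lies in a single component of the preimage of a small disk around $a_j$. This component is not mapped bijectively, because otherwise points approaching $\Gamma_j$ would converge in $\Omega$. So it is a logarithmic end, and its curve is $\Gamma_j$, by (c).

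Thus $\Pi$, written in a uniformizing coordinate, is of Speiser type with exactly $k$ logarithmic ends. By Nevanlinna's theorem, $\Pi=f\circ z$ with $z:\Omega\to\C$ a diffeomorphism and $\cS(f)$ a polynomial of degree $k-2$. The coordinate $z$ is unique up to an affine map, which is fixed by $z(o)=0$ and $f'(0)=1$. This proves part (i).

\subsection{Completion of the proof of Theorem \ref{main}}
Let $\Omega_j\in\cM_k$ lie over $f_j$, with $f_j\to f$ in $\cN_k$. By Claim \ref{dirichlet}, Proposition \ref{compact} applies with $S_j=S=\C$. As in the proof of Theorem \ref{speiser}, the limit is an element of $\cM_k$ lying over $f$. So the map $\cM_k\to\cN_k$ is proper.

Finally, let $(f_s)$ be a path in $\cN_k$. For each $j$, Theorem \ref{riemann} gives a compact connected set $\mathcal K_j$ of triples $(s,w,u)$, where $(w,u)$ is a normalized solution on $(\{|z|<j\},f_s)$ and every $s$ appears. Extend $w$ and $u$ to $\C$ by making them constant along rays outside the disk.

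By Proposition \ref{compact}, the union of the $\mathcal K_j$ is relatively compact for locally uniform convergence. So a subsequence converges in the Hausdorff sense to a compact connected set $\mathcal K$, in which every $s$ appears. Each element of $\mathcal K$ is a limit of the kind described in Proposition \ref{compact}, and so it is a Serrin domain lying over $f_s$. This proves part (iii). \qed

\section*{Appendix: A gradient bound}
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

The following is a version of Weinberger's estimate \cite{We} for complete immersed domains. The rescaling is in the spirit of \cite{RSW}.

\begin{lemma}\label{appendix}
On a Serrin domain, let $d$ be the flat distance to the boundary. Then $u\geq d^2/2$ and $|\nabla u|^2+2u\le1$.
\end{lemma}
\begin{proof}
Fix $x\in\Omega$ and write $d=d(x)$. By completeness, $w$ maps a neighborhood of $x$ isometrically onto a disk of radius $d$, and one radius of this disk ends on $\partial\Omega$. Rotate so that this radius points in the direction $1$. On the unit disk put
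$$U(z)=\frac{u(w(x)+dz)}{d}=\frac d2(1-|z|^2)+H(z).$$
The function $H$ is harmonic, and $H\geq0$ by the maximum principle. This gives $u(x)\geq d^2/2$.

By Harnack's inequality, $\frac{1+s}{1-s}H(s)$ is nondecreasing for $0\le s<1$. At the end of the radius $u=0$ and $|\nabla u|=1$. Therefore
\begin{equation}\tag{A.1}\label{harnack}
d+\frac{1+s}{2(1-s)}\,H(s)\le1\qquad(0\le s<1).
\end{equation}
So $d\le1$ and $H(0)\le2$. Hence $|\nabla u(x)|=|\nabla H(0)|\le4$, and $P$ is bounded.

Take points at which $P$ tends to its supremum. Along a subsequence, $d$ and $H$ converge, and \eqref{harnack} holds for the limits. The limit function $|\nabla U|^2+2dU$ attains its maximum, equal to $\sup P$, at $0$. Its Laplacian is $2|D^2H|^2$. So it is constant and $H$ is affine.

By \eqref{harnack}, $H(1)=0$. Since $H\geq0$, this gives $H=\lambda(1-\Re z)$ with $\lambda\geq0$, and \eqref{harnack} gives $d+\lambda\le1$. Evaluating the constant at $z=1$, we find $\sup P=(d+\lambda)^2\le1$.
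\end{proof}

\begin{thebibliography}{GKKRS}

\bibitem[ABKT]{ABKT} A. Abanov, C. B\'en\'eteau, D. Khavinson, R. Teodorescu, A free boundary problem associated with the isoperimetric inequality, \emph{J. Anal. Math.} 139 (2019).

\bibitem[CFM]{CFM} A. Cerezo, I. Fern\'andez, P. Mira, On the classification of Serrin planar domains, arXiv:2601.09649.

\bibitem[DDMW]{DDMW} J. D\'avila, M. del Pino, M. Musso, M. H. Wheeler, Overhanging solitary water waves, arXiv:2409.01182.

\bibitem[Ec]{Ec} K. Ecker, Area maximizing hypersurfaces in Minkowski space having an isolated singularity, \emph{Manuscripta Math.} 56 (1986).

\bibitem[Ep]{Ep} C. L. Epstein, Envelopes of horospheres and Weingarten surfaces in hyperbolic 3-space, preprint, 1984.

\bibitem[FMW]{FMW} M. M. Fall, I. A. Minlend, T. Weth, Unbounded periodic solutions to Serrin's overdetermined boundary value problem, \emph{Arch. Ration. Mech. Anal.} 223 (2017).

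\bibitem[GT]{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem[GKKRS]{GKKRS} K. Gro{\ss}e-Brauckmann, N. Korevaar, R. Kusner, J. Ratzkin, J. M. Sullivan, Coplanar $k$-unduloids are nondegenerate, \emph{Int. Math. Res. Not.} (2009).

\bibitem[GKS1]{GKS1} K. Gro{\ss}e-Brauckmann, R. Kusner, J. M. Sullivan, Triunduloids: embedded constant mean curvature surfaces with three ends and genus zero, \emph{J. Reine Angew. Math.} 564 (2003).

\bibitem[GKS2]{GKS2} K. Gro{\ss}e-Brauckmann, R. Kusner, J. M. Sullivan, Coplanar constant mean curvature surfaces, \emph{Comm. Anal. Geom.} 15 (2007).

\bibitem[HM]{HM} L. Hauswirth, P. Mira, All Serrin bands are unduloidal, arXiv:2610.20581.

\bibitem[Kh]{Kh} D. Khavinson, Symmetry and uniform approximation by analytic functions, \emph{Proc. Amer. Math. Soc.} 101 (1987).

\bibitem[Ku]{Ku} R. Kusner, Conformal structures and necksizes of embedded constant mean curvature surfaces, in \emph{Global Theory of Minimal Surfaces}, Clay Math. Proc. 2, 2005.

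\bibitem[LS]{LS} J. Leray, J. Schauder, Topologie et \'equations fonctionnelles, \emph{Ann. Sci. \'Ecole Norm. Sup.} 51 (1934).

\bibitem[Ne]{Ne} R. Nevanlinna, \"Uber Riemannsche Fl\"achen mit endlich vielen Windungspunkten, \emph{Acta Math.} 58 (1932).

\bibitem[OS]{OS} B. Osgood, D. Stowe, The Schwarzian derivative and conformal mapping of Riemannian manifolds, \emph{Duke Math. J.} 67 (1992).

\bibitem[RS]{RS} A. Ros, P. Sicbaldi, Geometry and topology of some overdetermined elliptic problems, \emph{J. Differential Equations} 255 (2013).

\bibitem[RSW]{RSW} D. Ruiz, P. Sicbaldi, J. Wu, Modica type estimates and curvature results for overdetermined elliptic problems, arXiv:2306.03658.

\bibitem[Sa]{Sa} M. Sakai, Regularity of a boundary having a Schwarz function, \emph{Acta Math.} 166 (1991).

\bibitem[Se]{Se} J. Serrin, A symmetry problem in potential theory, \emph{Arch. Ration. Mech. Anal.} 43 (1971).

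\bibitem[Tr]{Tr} M. Traizet, Classification of the solutions to an overdetermined elliptic problem in the plane, \emph{Geom. Funct. Anal.} 24 (2014).

\bibitem[We]{We} H. F. Weinberger, Remark on the preceding paper of Serrin, \emph{Arch. Ration. Mech. Anal.} 43 (1971).

\end{thebibliography}

\end{document}
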